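\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Ga}{\mathbf G_{\rm a}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Zb}{\overline Z}
\newcommand{\Hb}{\overline H}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rd}{\mathrm d}

\title{On the boundedness of N\'eron models\\ of abelian varieties.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

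\section{Introduction.}
The purpose of this article is to prove that the N\'eron models of abelian
varieties of a given dimension form a bounded family, whatever the
ramification and whatever the residue field. Let $D$ be a discrete valuation
ring, with fraction field $K$ and residue field $k$ of characteristic
$p\geq0$. For an abelian variety $A_K$ of dimension $g$ over $K$ we write $A$
for its N\'eron model, $A^0$ for the identity component of $A$, and $\Phi$ and
$t$ for the group of components and the toric rank of the geometric special
fibre.

When $g=1$, $A^0$ is the smooth locus of a minimal Weierstrass cubic
\cite{Neron,Tate}. So the cube of an ample line bundle is very ample on $A^0$,
and all the $A^0$, over all $D$, come from a single group scheme over
$\Z[a_1,a_2,a_3,a_4,a_6]$. For $g>1$, Raynaud \cite{Raynaud} proved that $A$
is quasi-projective, but the degree of his embedding depends on $A_K$, as does
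the number of blow-ups in N\'eron's construction. We show that both properties
of elliptic curves persist in every dimension.
\begin{enumerate}
\item Lefschetz's embedding theorem holds for N\'eron models. There is an
integer $n(g)$ such that, for all $D$, all $A_K$ and all ample $L$ on $A_K$,
the bundle $L^n$ is very ample on $A^0$ for $n\geq n(g)$
(Thm.~\ref{thm:lef}).
\item For given $g$ and a given degree of polarization, there is one smooth
group scheme, over a base of finite type over $\Z$, of which all the $A^0$ over
all strictly henselian $D$ are pull-backs. The same is true of the whole
N\'eron models with $t=0$ (Thm.~\ref{thm:fam}).
\end{enumerate}
In particular the special fibres in question, with their unipotent parts and
their extension classes, lie in finitely many algebraic families. This is the
finiteness in the classification of Kodaira and N\'eron, for arbitrary $g$.

Results of this kind were available under restrictions on the reduction. In
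the semi-stable case the boundedness of $A^0$ follows from the
compactifications of Faltings and Chai \cite{FC}; see \cite{AN} for very
ampleness. If $A_K$ becomes semi-stable over a tame extension, then $A$ is the
fixed locus of a finite group in a Weil restriction, by Edixhoven \cite{Edi92};
this is used to bound degrees in \cite{LY}. For wild extensions the fixed locus
is not smooth, and its defect of smoothness is unbounded. For jacobians, the
combinatorics of the special fibre is controlled by the work of Artin and
Winters \cite{AW} and Lorenzini \cite{Lor90}. A recent account of projective
models without base change is \cite{Kollar}. I know of no earlier form of 1 or
2 that allows wild ramification when $g>1$.

The prime-to-$p$ part of $\Phi$ was bounded by Lenstra and Oort \cite{LO} and
by Lorenzini \cite{Lor93}, and classified by Edixhoven \cite{Edi95}. For the
$p$-part there are bounds on the exponent \cite{ELL}, and in
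\cite[\S7]{Edi95} it is expected that the order is bounded in terms of $g$
when $t=0$. We obtain that bound along the way, for imperfect residue fields
as well (Cor.~\ref{cor:phi}).

We argue by contradiction over an ultraproduct $R$ of discrete valuation
rings, in the manner of van den Dries and Schmidt \cite{vdDS}. This is a
valuation ring of infinite rank, over which N\'eron's smoothening process need
not terminate. We replace that process by an induction through the primes of
$R$, combined with one dilatation that deals with all additive equations at
once. The estimate for the Cartier operator used there is of a kind due to
Anderson \cite{Anderson}, and the choice of a largest lattice recalls the
maximal models of Gardeyn \cite{Gardeyn}. Kaib and Werner \cite{KW} construct
N\'eron models over valuation rings of higher rank after a finite extension of
the field; here no extension is allowed. The method gives no values for the
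constants.

In \S\ref{sec:ultra} we collect facts on ultraproducts and dilatations. The
smoothening theorem over $R$ is stated and proved in \S\ref{sec:smooth}, using
a result on additive functions that is established in \S\ref{sec:add}. The
examples of \S\ref{sec:ex} show why the classical arguments do not suffice.
The results on N\'eron models are deduced in \S\ref{sec:bound}, and
\S\ref{sec:rem} contains complements.

All group schemes are commutative and written additively. The unit section,
and over a local base also its closed point, is denoted by $e$, and $\omega_G$
is the cotangent module of $G$ along $e$. Closures are schematic. We
abbreviate $R/aR$ to $R/a$.

\section{Ultraproducts and dilatations.}\label{sec:ultra}
Let $(D_i)_{i\geq1}$ be strictly henselian discrete valuation rings, with
fraction fields $K_i$; the characteristics may vary with $i$. We fix a
non-principal ultrafilter on the set of indices, to which ``almost all''
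refers. The ultraproduct $R$ of the $D_i$ is the ring of sequences modulo those
that vanish for almost all $i$. It is a henselian valuation ring with separably
closed residue field $\kappa$, and its fraction field $F$ is the ultraproduct
of the $K_i$. For a prime $\fp$ of $R$, the ring $R/\fp$ is a valuation ring
with fraction field $\kappa(\fp)$, and every element outside $\fp$ divides
every element of $\fp$.

We use the following facts over a valuation ring. Torsion free modules are
flat, and free if finitely generated. The theorem on elementary divisors holds
for finitely generated submodules of a free module of finite rank. A flat
scheme of finite type is of finite presentation \cite[I.3.4.7]{RG}. So, in a
group scheme of finite presentation, the closure of a closed subgroup of the
generic fibre is a flat subgroup scheme of finite presentation. The fibres of a
flat group scheme $G$ of finite presentation all have the same dimension $d$
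\cite[VI$_{\rm B}$.4.3]{SGA3}. Hence $G$ is smooth as soon as $\omega_G$ is
generated by $d$ elements.

An $R$-scheme $X$ of finite presentation is defined over a finitely generated
subring $R_0$, and the inclusion $R_0\to R$ lifts to maps $R_0\to D_i$ for
almost all $i$. Thus $X$ gives $D_i$-schemes $X_i$ for almost all $i$, and
$X(R)$ is the ultraproduct of the $X_i(D_i)$. The same applies to morphisms,
line bundles and sections, and also with $F$ and $K_i$ in place of $R$ and
$D_i$. Group laws, smoothness, separatedness, open and closed immersions, and
geometric connectedness of the fibres pass to almost all $i$
\cite[\S\S8, 9, 17.7]{EGA}. A subset of $X(R)$ is called \emph{internal} if it
is an ultraproduct of subsets of the $X_i(D_i)$. Finite intersections of
internal sets are internal, and so are their images and inverse images under
morphisms.

\begin{lemma}\label{lem:span}
The submodule generated by an internal subset $E$ of $R^r$ is generated by at
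most $r$ elements of $E$.
\end{lemma}
\begin{proof}
The span of a subset $E_i$ of $D_i^r$ is free of rank at most $r$. By
Nakayama's lemma it is generated by at most $r$ elements of $E_i$. Now pass to
the ultraproduct.
\end{proof}

\begin{lemma}\label{lem:points}
Let $W$ be a smooth affine $R$-scheme with geometrically integral fibres,
$f\in\cO(W)$ and $a\in R$. If $f(x)\in aR$ for all $x\in W(R)$, then
$f\in a\cO(W)$.
\end{lemma}
\begin{proof}
The $R$-module $\cO(W)$ is projective \cite[I.3.3.1]{RG}, hence free. So if
$f\neq0$ we can write $f=bf'$, with $b\in R$ and $f'$ non-zero on $W_\kappa$.
As $R$ is strictly henselian, $f'(x)$ is a unit for some $x\in W(R)$. Hence
$a$ divides $b$.
\end{proof}

By a \emph{model} over a strictly henselian valuation ring $V$ we mean a
smooth separated group scheme of finite presentation with connected fibres.
If $G$ has all these properties except the last, then $G^0$ is a model and
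$G^0(V)$ has finite index in $G(V)$. An open neighbourhood $U$ of $e$ in a
model $G$ is dense in every fibre. Put
\[
W_U=\{(x,y)\in U\times U : x+y\in U\}.
\]
We will use Weil's extension lemma \cite[XVIII.2.3]{SGA3}: after any base
change, a morphism $u$ from $U$ to a group scheme that satisfies
$u(x+y)=u(x)+u(y)$ on $W_U$ extends uniquely to a homomorphism on $G$.

\begin{lemma}\label{lem:ext}
Let $G$ and $G'$ be models over a strictly henselian valuation ring $V$, with
the same generic fibre. If $G(V)\cap G'(V)$ has finite index in $G(V)$, then
the identity of the generic fibre extends to a homomorphism $G\to G'$.
\end{lemma}
\begin{proof}
Let $Y\subset G\times G'$ be the closure of the diagonal of the generic fibre,
so that $Y(V)=G(V)\cap G'(V)$. On closed fibres, the image of $Y\to G$ is a
closed subgroup of which finitely many translates cover all rational points.
These points are dense and the fibre is irreducible. So the map on closed
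fibres is surjective, and therefore flat. By the fibrewise criterion,
$\cO_{G,e}\to\cO_{Y,e}$ is faithfully flat. The two rings are domains with the
same fraction field, hence equal. Thus the identity extends to a morphism from
a neighbourhood of $e$ in $G$ to $G'$, and Weil's lemma applies.
\end{proof}

Let $G$ be a model over $R$, let $0\neq a\in R$, and let $Y$ be a closed
subgroup scheme of finite presentation of $G\otimes R/a$, with ideal
$\mathcal J\subset\cO_G$. The \emph{dilatation} of $G$ in $Y$ is
$G^Y=\Spec\cO_G[\mathcal J/a]$; see \cite[\S3.2]{BLR}, and \cite{MRR} for
arbitrary bases. It is flat, of finite presentation, affine over $G$, and equal
to $G$ over $R[1/a]$. A morphism from a flat $R$-scheme to $G$ lifts to $G^Y$,
necessarily uniquely, if and only if it factors through $Y$ modulo $a$. So
$G^Y$ is a group scheme. It is smooth if $Y$ is smooth over $R/a$ \cite{MRR}.
For other $Y$ we have the following criterion.

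\begin{lemma}\label{lem:crit}
Let $U=\Spec B$ be a neighbourhood of $e$ in $G$, and $I\subset B$ the ideal of
the unit section. Suppose that $Y\cap U$ is defined in $U\otimes R/a$ by $aM$,
where $M$ is an $R$-module with $I\subset M\subset a^{-1}I$ and $M/I$ finitely
generated. Let $I'$ be the ideal of $B[M]$ generated by $M$. Suppose that the
kernel of the map $M\to a^{-1}\omega_G$, $f\mapsto\rd f(e)$, lies in $I'^2$.
Then $G^Y$ is smooth, and $\omega_{G^Y}$ is the image of this map.
\end{lemma}
\begin{proof}
The inverse image of $U$ in $G^Y$ is $\Spec B[M]$, and $I'$ is the ideal of the
unit section there. Since $M$ generates the $R$-algebra $B[M]$, the map
$M\to I'/I'^2=\omega_{G^Y}$ is onto. The map in the statement factors through
it, and by hypothesis has the same kernel. So $\omega_{G^Y}$ is a finitely
generated submodule of $a^{-1}\omega_G$ containing $\omega_G$. It is therefore
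free, of rank the relative dimension of $G$.
\end{proof}

\section{Smoothening over $R$.}\label{sec:smooth}
The notation is that of \S\ref{sec:ultra}. We show that a subgroup of the
generic fibre of a model can be made smooth in finitely many steps, losing only
a finite index in a given internal group of points. Only the case $\fp=0$ of
the theorem will be applied, but the induction needs all primes.

\begin{definition}
Let $G$ be a model over $R$, $\Gamma$ a subgroup of $G(R)$ and $\fp$ a prime of
$R$. A \emph{$\fp$-modification} of $(G,\Gamma)$ is a homomorphism of models
$G'\to G$ that is an isomorphism over $R[1/a]$ for some $a\notin\fp$, and for
which $\Gamma\cap G'(R)$ has finite index in $\Gamma$.
\end{definition}

A $\fp$-modification of $(G',\Gamma\cap G'(R))$ is then also one of
$(G,\Gamma)$. The property is preserved when $\fp$ or $\Gamma$ is made smaller.
If $\Gamma$ is internal, so is $\Gamma\cap G'(R)$.

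\begin{theorem}\label{thm:smooth}
Let $G$ be a model over $R$, $\fp$ a prime of $R$, and $Z$ a smooth closed
subgroup of $G\otimes\kappa(\fp)$. Let $\Gamma\subset G(R)$ be an internal
subgroup whose image in $G(\kappa(\fp))$ lies in $Z$. Then there is a
$\fp$-modification $G'$ of $(G,\Gamma)$ such that the closure of $Z$ in
$G'\otimes R/\fp$ is smooth over $R/\fp$.
\end{theorem}
\begin{proof}
Let $\Zb$ be the closure of $Z$ in $G\otimes R/\fp$. We keep $G$ fixed, let
$(\fp,Z,\Gamma)$ vary, and use noetherian induction on the closed subscheme
$\Zb\otimes\kappa$ of $G\otimes\kappa$.

Let $d$ be the relative dimension of $G$ and put $n=d-\dim Z$. Let $U=\Spec B$
be a neighbourhood of $e$, and $I$ the ideal of the unit section. The kernel of
$\omega_G\otimes R/\fp\to\omega_{\Zb}$ is finitely generated of rank $n$. So
there are $t_1,\ldots,t_d\in I$ whose differentials form a basis of $\omega_G$,
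and $\delta_1,\ldots,\delta_n\in R\setminus\fp$, such that this kernel has the
basis $\delta_j\rd t_j$ ($j\leq n$). If all $\delta_j$ are units, then $\Zb$ is
smooth. Otherwise let $\delta$ be one of the $\delta_j$ that is divisible by
all the others, and put
\[
\fq=\sqrt{\delta R},\qquad c=\delta^2,\qquad
\Delta=\{x\in G(R): (x\bmod c)\in\Zb(R/c)\}.
\]
Then $\fq$ is a prime containing $\fp$. The group $\Delta$ contains $\Gamma$,
and it is internal, being the group of $R$-points of a dilatation. The fibre
$\Zb\otimes\kappa(\fq)$ has dimension $d-n$ and a cotangent space of larger
dimension. So it is not smooth, and by Cartier's theorem $\kappa(\fq)$ has
characteristic $p>0$.

For a divisor $c'$ of $c$, we say that a $\fp$-modification $G'$ of
$(G,\Delta)$ \emph{has level $c'$} if $G'\otimes R/c'\to G\otimes R/c'$ factors
through $\Zb$. We will find a modification of some level in $\fq$, raise the
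level to $c$, and show that level $c$ suffices.

\medskip\noindent\emph{A first level.}
Let $H$ be the Zariski closure of the image of $\Delta$ in
$G\otimes\kappa(\fq)$. As the closure of a group of rational points it is a
smooth subgroup. It lies in $\Zb\otimes\kappa(\fq)$, because $c\in\fq$. Its
closure $\Hb$ over $R/\fq$ is thus a closed subscheme of $\Zb\otimes R/\fq$,
defined by an ideal $\mathcal J$ of finite type. Since $\Hb$ is flat,
$\mathcal J\otimes\kappa$ is the ideal of $\Hb\otimes\kappa$ in
$\Zb\otimes\kappa$. If this ideal were zero, then $\mathcal J$ would vanish
near $e$, by Nakayama's lemma. Then $\Zb\otimes\kappa(\fq)$ would agree with
$H$ near the origin, and would be smooth. Hence $\Hb\otimes\kappa$ is strictly
smaller than $\Zb\otimes\kappa$.

By induction there is a $\fq$-modification $G_1$ of $(G,\Delta)$ such that the
closure $H_1$ of $H$ in $G_1\otimes R/\fq$ is smooth. The map $G_1\to G$ sends
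$H_1$ into $\Zb$, and $\Delta_1=\Delta\cap G_1(R)$ reduces into $H_1(R/\fq)$.
Now $R/\fq$ is the filtered direct limit of the $R/b$ with $b\in\fq$. So for
some $b\in\fq$ dividing both $\delta$ and $p$, the group $H_1$ extends to a
smooth closed subgroup scheme $Y$ of $G_1\otimes R/b$ that maps into $\Zb$.

Cover $G_1$ by finitely many affine opens, and on each choose finitely many
functions that define $Y$ modulo $b$. Each of these functions takes values in
$\fq$ on the points of $\Delta_1$ where it is defined. By
Lemma~\ref{lem:span}, one of its values divides all the others. Replacing $b$
by a suitable divisor in $\fq$, we may therefore assume that $\Delta_1$ reduces
into $Y(R/b)$. The dilatation $G_1^Y$ is then smooth, and its $R$-points
contain $\Delta_1$. Its identity component is a $\fp$-modification of
$(G,\Delta)$ of level $b$.

\medskip\noindent\emph{Raising the level.}
Suppose that $G'$ has level $c'$, with $b\mid c'$. Let $a$ be a divisor of $b$
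such that $c'a\mid c$. We construct a modification of level $c'a$.

The fppf quotient $Q=(G\otimes R/\fp)/\Zb$ is a group algebraic space of finite
presentation over $R/\fp$, by Artin's theorem \cite[Tag~04S6]{Stacks}, and
$\Zb$ is the kernel of the quotient map. Let $T$ be a flat $R$-scheme. Since
$a\mid c'$, the ideal of $T\otimes R/c'$ in $T\otimes R/c'a$ has square zero,
and division by $c'$ identifies it with the structure sheaf of $T\otimes R/a$.
So there is an isomorphism of groups, functorial in $T$,
\[
\ker\bigl(Q(T\otimes R/c'a)\to Q(T\otimes R/c')\bigr)\cong
\Hom_R\bigl(\omega_Q,\cO(T\otimes R/a)\bigr).
\]
For $T=G'$, the homomorphism $G'\otimes R/c'a\to Q$ lies in this kernel.
Evaluating it on generators of $\omega_Q$ gives functions $h_1,\ldots,h_m$ on
$G'\otimes R/a$. Functoriality for the sum and the two projections
$G'\times G'\to G'$ shows that the $h_j$ are homomorphisms to $\Ga$.
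Functoriality for sections shows that they vanish on $\Delta\cap G'(R)$, since
$c'a\mid c$. As $a\mid p$ and $a\notin\fp$, Prop.~\ref{prop:add} below gives a
$\fp$-modification $G''$ of $(G',\Delta\cap G'(R))$ on which the $h_j$ pull
back to zero. By functoriality once more, $G''$ has level $c'a$.

We apply this with $a=b$ as long as $c'b\mid c$, and then with $a=c/c'$. Some
power of $b$ is divisible by $c$, because $b\in\fq=\sqrt{\delta R}$. So after
finitely many steps we have a $\fp$-modification $G'$ of $(G,\Delta)$ of
level~$c$.

\medskip\noindent\emph{Level $c$ suffices.}
We compare $G'$ with an explicit small model $E$. Let $G(\delta)$ be the
dilatation of $G$ in the unit section of $G\otimes R/\delta$. It is a model,
and $G(\delta)\otimes R/\delta$ is a vector group with linear coordinates
$\tau_j=t_j/\delta$. Dilate $G(\delta)$ in the subgroup of this vector group
given by $\delta_j\tau_j=0$ ($j\leq n$). In Lemma~\ref{lem:crit}, the module $M$
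is then generated by the ideal $I_1$ of the unit section of $G(\delta)$ and the
elements $\delta_j\tau_j/\delta$. Suppose that
$x+\sum r_j\delta_j\tau_j/\delta$, with $x\in I_1$ and $r_j\in R$, has
differential zero at $e$. Then all $r_j\delta_j/\delta$ lie in $R$, so the
element lies in $I_1$, and hence in $I_1^2$. Therefore the dilatation is
smooth. Its identity component $E$ is a model, and $\omega_E$ has the basis
\[
(\delta_j/c)\,\rd t_j\quad(j\leq n),\qquad \delta^{-1}\rd t_j\quad(j>n).
\]

A point $x\in E(R)$ satisfies $I(x)\subset\delta R$, and
$\delta_jt_j(x)\in cR$ for $j\leq n$. Every equation of $\Zb$ on $U$ is a
combination of the $\delta_jt_j$ modulo $I^2+\fp B$, so it vanishes at $x$
modulo $c$. Hence $E(R)\subset\Delta$, and $E(R)\cap G'(R)$ has finite index in
$E(R)$. Lemma~\ref{lem:ext} gives a homomorphism $E\to G'$ over $G$.

Choose $f_1,\ldots,f_n\in I$ that vanish on $\Zb\cap U$ and have
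$\rd f_j(e)=\delta_j\rd t_j$. Since $G'$ has level $c$, the $f_j/c$ are regular
on the inverse image of $U$ in $G'$. Their differentials at $e$ map to part of
a basis of $\omega_E$. So they are linearly independent in
$\omega_{G'}\otimes\kappa$. The $f_j/c$ vanish on $Z$, hence on its closure
$Z'$ in $G'\otimes R/\fp$. It follows that $\omega_{Z'}$ is generated by $d-n$
elements, and that $Z'$ is smooth.
\end{proof}

\section{Additive functions.}\label{sec:add}
Here we prove the proposition that was used to raise the level. Throughout the
section, $p$ is a prime number and $a$ is a non-zero element of $R$ with
$p\in aR$. The case $p=0$ in $R$ is included.

\begin{proposition}\label{prop:add}
Let $G$ be a model over $R$ and $\Gamma\subset G(R)$ an internal subgroup. Let
$h_1,\ldots,h_m$ be homomorphisms $G\otimes R/a\to\Ga$ that vanish on $\Gamma$.
Then there is a homomorphism of models $G'\to G$, an isomorphism over $R[1/a]$,
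such that $\Gamma\cap G'(R)$ has finite index in $\Gamma$ and the $h_j$ pull
back to zero on $G'\otimes R/a$.
\end{proposition}

The dilatation in the common kernel of the $h_j$ is in general not smooth. We
therefore add more additive functions, all taken from one finitely generated
module in which $p$th roots can be extracted. We may assume that $a$ is not a
unit. Let $U=\Spec B$ be a neighbourhood of $e$ in $G$ that has \'etale
coordinates $x_1,\ldots,x_d$, and let $I$ be the ideal of the unit section.

\begin{lemma}\label{lem:cartier}
Every finite subset of $I$ lies in a finitely generated $R$-submodule $V$ of
$I$ with the following property. If $f\in V$ and $\rd f=0$ on $U\otimes R/a$,
then $f$ is congruent modulo $aB$ to an $R$-linear combination of $p$th powers
of elements of $V$.
\end{lemma}
\begin{proof}
Choose $y_1,\ldots,y_r\in I$ that generate the $R$-algebra $B$. Let $V_n$ be
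the span of the monomials in the $y_j$ of degrees $1,\ldots,n$. Let
$P_n\subset B/aB$ be the span of the $p$th powers of the monomials of degrees
$0,\ldots,n$, and let $P$ be the union of the $P_n$. Since $B/aB$ is smooth
over the $\mathbf F_p$-algebra $R/a$, it is free over the subring $P$ on the
$x^\gamma$ with all $0\leq\gamma_j<p$, and $P$ is the kernel of $\rd$. Let
$C\colon B/aB\to P$ be the coefficient of $x^0$. It is $P$-linear, and the
identity on $P$.

Choose $n_0$ such that $C(y^\gamma)\in P_{n_0}$ whenever all $\gamma_j<p$.
From $C(y^{p\beta+\gamma})=y^{p\beta}C(y^\gamma)$ we get
\[
C(V_n)\subset P_{\lfloor n/p\rfloor+n_0}\subset P_n
\qquad\text{for } n\geq2n_0.
\]
If $f\in V_n$ and $\rd f=0$ modulo $a$, then $f\equiv C(f)$ lies in $P_n$.
Evaluation at $e$ shows that the monomial $1$ does not occur. So $V=V_n$ will
do, for $n$ large.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop:add}]
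Lift the $h_j|_U$ to elements $\tilde h_j$ of $I$, and choose $V$ as in
Lemma~\ref{lem:cartier} containing them. It is a free $R$-module; let $V^*$ be
its dual. Put $W=W_U$. This is the intersection of two affine opens of
$G\times G$, so it is smooth and affine, with geometrically integral fibres.
Let $S\subset V^*$ be the submodule generated by $aV^*$ and the linear forms
\begin{align*}
&v\mapsto v(x), && x\in\Gamma\cap U(R),\\
&v\mapsto v(x+y)-v(x)-v(y), && (x,y)\in W(R).
\end{align*}
By Lemma~\ref{lem:span}, $S$ is finitely generated. So $V$ has a basis
$v_1,\ldots,v_r$ such that $S$ has the basis $\alpha_lv_l^*$, for certain
divisors $\alpha_l$ of $a$. Put $u_l=v_l/\alpha_l$, and
\[
\Lambda=\bigoplus_lRu_l=\{u\in V\otimes F: s(u)\in R\text{ for all }s\in S\}.
\]
The hypotheses on the $h_j$ imply that $\tilde h_j/a\in\Lambda$.

For $u\in\Lambda$, the function $au\in V$ is additive modulo $a$ at all points
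of $W(R)$. By Lemma~\ref{lem:points} it is additive on $W\otimes R/a$, so it
extends to a homomorphism $G\otimes R/a\to\Ga$. Let $Y$ be the common kernel of
the homomorphisms given by $u_1,\ldots,u_r$. The $h_j$ vanish on $Y$.

We show that $G^Y$ is smooth, by applying Lemma~\ref{lem:crit} to
$M=I+\Lambda$. Let $u\in\Lambda$ and $w\in I$ satisfy $\rd(u+w)(e)=0$, and put
$f=au$. Then $\rd f(e)\in a\omega_G$. The differential of a homomorphism to
$\Ga$ is translation invariant, so $\rd f=0$ on all of $U\otimes R/a$. Since
the $p$th power map is additive modulo $a$, Lemma~\ref{lem:cartier} gives
$c_l\in R$ with
\[
f\equiv\sum_lc_lv_l^p\pmod{aB}.
\]
Consider the set
\[
S'=\Bigl\{s\in V^*:\sum_lc_l\,s(v_l)^p\in aR\Bigr\}.
\]
It is a submodule of $V^*$, because $p\in aR$, and it contains $aV^*$. Each of
the other generators $s$ of $S$ is a signed sum of evaluations at points. For
such an $s$ we have $\sum_lc_ls(v_l)^p\equiv s(f)=as(u)\equiv0$ modulo $a$.
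Hence $S\subset S'$. Taking $s=\alpha_lv_l^*$, we find that
$c_l'=c_l\alpha_l^p/a$ lies in $R$ for every $l$. Therefore
\[
u+w-\sum_lc_l'u_l^p=w+\frac1a\Bigl(f-\sum_lc_lv_l^p\Bigr)\in B.
\]
This element and its differential vanish at $e$, so it lies in $I^2$. Thus
$u+w\in I'^2$, and $G^Y$ is smooth.

By construction $G^Y(R)$ contains $\Gamma\cap U(R)$. Let $H$ be the Zariski
closure of the image of $\Gamma$ in $G_\kappa$. Let $x\in\Gamma$ have its
reduction $\bar x$ in $H^0$. The open sets $U$ and $\bar x-U$ both meet the
irreducible group $H^0$, in which the image of $\Gamma$ is dense. So $x$ is a
sum of two elements of $\Gamma\cap U(R)$. Hence $\Gamma\cap G^Y(R)$ has finite
index in $\Gamma$, and we can take $G'=(G^Y)^0$.
\end{proof}

\section{Examples.}\label{sec:ex}
The examples of this section are not used in the proofs. The first illustrates
\S\ref{sec:add}, and the others show the limits of the theorems of
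\S\ref{sec:bound} and of the classical methods.

\begin{example}
Let $D=k[[\pi]]$, with $k$ algebraically closed of characteristic $p>0$. For
$N\geq0$, let $Z\subset\Ga^2$ be given by
\[
y^p=\pi x^p+\pi^{1+(p-1)N}x.
\]
N\'eron's process divides $y$ and $x$ by $\pi$ in turn, and stops after $2N+1$
steps. Over an ultraproduct with $N\to\infty$ it never stops. But a comparison
of valuations shows that the additive functions $x'=x/\pi^N$ and
$y'=y/\pi^{N+1}$ are integral on $Z(D)$. Adjoining them gives the smooth group
$\pi^{p-1}y'^p=x'^p+x'$ in one step, and its degree does not depend on $N$.
\end{example}

\begin{example}
Elliptic curves of type ${\rm I}_n$ show that the whole N\'eron models are not
bounded when $t>0$. Those of type ${\rm I}_n^*$ have $t=0$. Their N\'eron
models are bounded, although their minimal regular models are not.
\end{example}

\begin{example}
Thm.~\ref{thm:lef} is false for arbitrary smooth models. Let $E$ be an elliptic
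curve over $D$, let $L$ be ample on $A=E\times E$, and let $C\subset A_k$ be
the graph of multiplication by $m$. Fix $n$. For $m$ large, no non-zero section
of $L^n$ on $A_k$ vanishes on $C$. Then $L^n$ has the same sections on the
dilatation $A^C$ as on $A$, and they contract the special fibre of $A^C$ to a
curve.
\end{example}

\begin{example}
Lefschetz's own proof uses products of translates of a theta function. These do
not suffice on N\'eron models. Let $D'/D$ be a totally ramified finite
separable extension of degree $m>1$, let $E$ be an elliptic curve over $D'$,
and let $A$ be its Weil restriction to $D$. The norm of the zero section of $E$
is a theta divisor on $A$. Its special fibre is $m$ times the kernel of
$A_k\to E_k$. So on $A_k$ all such products are invariant under that kernel,
which has dimension $m-1$.
\end{example}

\section{Boundedness of N\'eron models.}\label{sec:bound}
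We come to the two main results. The scheme $A^0$ is regular, and its special
fibre is an integral principal divisor. So every line bundle on $A_K$ extends
to $A^0$, uniquely up to isomorphism; we denote the extension by the same
letter.

\begin{theorem}\label{thm:lef}
For every $g$ there is an integer $n(g)$ with the following property. Let $D$
be a discrete valuation ring, $A_K$ an abelian variety of dimension $g$ over
its fraction field, and $L$ an ample line bundle on $A_K$. Then $L^n$ is very
ample on $A^0$ over $D$ for all $n\geq n(g)$.
\end{theorem}

Thus, with $N=n^g\chi(L)$, the scheme $A^0$ is open in a flat closed subscheme
of $\mathbf P^{N-1}_D$ with Hilbert polynomial $Nx^g$.

Let $T$ be a scheme of finite type over $\Z$ and $\cB\to T$ an abelian scheme.
A \emph{family of models} of $\cB$ consists of an affine scheme $S$ of finite
type over $\Z$, a smooth group scheme $\cU$ of finite type over $S$, an element
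$c\in\cO(S)$, a morphism $S[1/c]\to T$, and an isomorphism of $\cU_{S[1/c]}$
with the pull-back of $\cB$. Let $\tau\in T(K)$. We say that a group scheme
over $D$ with generic fibre $\cB_\tau$ \emph{occurs} in the family if it is
$s^*\cU$ for some $s\in S(D)$ whose generic point lies in $S[1/c]$ above
$\tau$.

\begin{theorem}\label{thm:fam}
Let $\cB\to T$ be as above. Let $D$ run through all strictly henselian discrete
valuation rings, and $A_K$ through the fibres $\cB_\tau$ with $\tau\in T(K)$.
\begin{enumerate}
\item There is a family of models of $\cB$, with $\cU$ separated and with
connected fibres, in which all the $A^0$ occur.
\item There is a family of models of $\cB$ in which all the N\'eron models $A$
of toric rank zero occur.
\end{enumerate}
\end{theorem}

For given $g$ and a given degree, there is one such $\cB\to T$, with a
polarization, that has all polarized abelian varieties of that dimension and
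degree, over all fields, among its fibres \cite[Prop.~7.3]{GIT}. So the theorem
contains the second statement of the introduction.

We will use Zarhin's trick \cite{Zarhin} in the following form. Let $\lambda$
be a polarization of $A_K$, with kernel killed by $m\geq1$. Let $\iota$ be a
$4\times4$ integer matrix with $\iota^{\rm t}\iota=m-1$. Then
\[
\begin{pmatrix}\lambda&\iota^{\rm t}\\ \iota&m\lambda^{-1}\end{pmatrix}
\]
is a principal polarization of $A_K^4\times(A_K^\vee)^4$, and it restricts to
$\lambda$ on the first factor $A_K$.

For $D$ strictly henselian, put $\ell=3$ if $p\neq3$ and $\ell=4$ if $p=3$. Let
$K'=K(A_K[\ell])$, over which $A_K$ has semi-stable reduction. Let $\Phi'$ be
the group of components over $K'$, and let $\Psi$ be the kernel of
$\Phi\to\Phi'$.

\begin{proposition}\label{prop:ultra}
With the notation of \S\ref{sec:ultra}, let $A_F$ be an abelian variety over
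$F$, and let $A_i$ be the N\'eron model of the corresponding abelian variety
over $K_i$. There are a model $N$ over $R$ with generic fibre $A_F$ and an
integer $\nu$ such that $N_i=A_i^0$ and $|\Psi_i|=\nu$ for almost all $i$.
\end{proposition}
\begin{proof}
The integer $\ell$ is the same for almost all $i$, and it is invertible in $R$.
Put $B_F=A_F^4\times(A_F^\vee)^4$ and $F'=F(A_F[\ell])$. Since $F$ contains the
$\ell$th roots of unity, all of $B_F[\ell]$ is rational over $F'$. The field
$F'$ is the ultraproduct of the fields $K_i'$. Let $R'$ be the ultraproduct of
their valuation rings $D_i'$. It is a strictly henselian valuation ring with
fraction field $F'$, and it is free of rank $[F':F]$ over $R$.

By \cite[IV.6.7, IV.6.9]{FC}, the moduli space of principally polarized abelian
varieties with level $\ell$ structure is open in a smooth proper algebraic
space over $\Z[1/\ell,\zeta_\ell]$, on which the universal abelian scheme
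extends to a semi-abelian scheme. On a small enough affine \'etale chart this
scheme is quasi-projective, the chart being normal \cite[Ch.~V, VI]{Raynaud}.
The $F'$-point given by $B_{F'}$ extends to an $R'$-point, which lifts to such
a chart. So $B_{F'}$ extends to a quasi-projective semi-abelian scheme $B'$
over $R'$.

Let $G$ be the Weil restriction of $B'$ from $R'$ to $R$. It is a smooth
separated group scheme of finite presentation \cite[\S7.6]{BLR}. Its geometric
fibres are products of extensions of fibres of $B'$ by connected unipotent
groups, so $G$ is a model. The generic fibre of $G$ contains $B_F$, and hence
$A_F$, as a closed subgroup. Put $\Gamma=A_F(F)\cap G(R)$. For almost all $i$,
the semi-abelian scheme $B_i'$ is the identity component of the N\'eron model
of its generic fibre \cite[\S7.4]{BLR}. Therefore $\Gamma$ is the ultraproduct
of the inverse images $\Gamma_i\subset A_i(D_i)$ of the groups $\Psi_i$.

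Apply Thm.~\ref{thm:smooth} with $\fp=0$ and $Z=A_F$, and let $N$ be the
identity component of the smooth closure that it provides. Then $N(R)$ is a
subgroup of $\Gamma$ of some finite index $\nu$. For almost all $i$, $N_i$ is a
model and $N_i(D_i)$ has index $\nu$ in $\Gamma_i$. The N\'eron mapping
property gives a homomorphism $N_i\to A_i^0$. Since
$A_i^0(D_i)\subset\Gamma_i$, Lemma~\ref{lem:ext} gives an inverse. So
$N_i=A_i^0$ and $\nu=[\Gamma_i:A_i^0(D_i)]=|\Psi_i|$.
\end{proof}

\begin{corollary}\label{cor:phi}
There is a constant $c(g)$ such that, for every discrete valuation ring $D$ and
every $A_K$ of dimension $g$, the group $\Phi$ has a subgroup of index at most
$c(g)$ that is generated by $t$ elements. In particular, $|\Phi|\leq c(g)$ if
$t=0$.
\end{corollary}
\begin{proof}
We may assume that $D$ is strictly henselian. First, $|\Psi|$ is bounded in
terms of $g$. By Zarhin's trick it is enough to see this for principally
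polarized varieties. A sequence of these with $|\Psi_i|\geq i$ would give
points of $T(K_i)$ for one $T$ of finite type over $\Z$. These would define an
abelian variety over $F$ that contradicts Prop.~\ref{prop:ultra}.

Let $J$ be the Galois group of $K'/K$; its order is bounded in terms of $g$.
Let $X$ and $X'$ be the character groups of the toric parts of the reductions
of $A_{K'}$ and of its dual. The monodromy pairing gives an exact sequence of
$J$-modules \cite[\S11]{SGA7}
\[
0\longrightarrow X'\longrightarrow\Hom(X,\Z)\longrightarrow\Phi'
\longrightarrow0.
\]
The group $\Hom(X,\Z)^J$ is free of rank $t$, as one sees on Tate modules
\cite[\S\S2, 3]{Edi95}. Its image in $\Phi'^J$ has index at most
$|{\rm H}^1(J,X')|\leq|J|^{g|J|}$. So the subgroup $\Phi/\Psi$ of $\Phi'^J$ has
a subgroup of at most that index generated by $t$ elements. Lift these elements
to $\Phi$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:fam}]
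Up to isomorphism there are only countably many families of models of $\cB$,
and a finite disjoint union of them is again one. Enumerate those of the kind
allowed in part~1. If part~1 is false, then for each $i$ there are $D_i$ and
$\tau_i\in T(K_i)$ such that $A_i^0$ occurs in none of the first $i$ families.
The $\tau_i$ define a point $\tau\in T(F)$. Let $N$ be the model of
$A_F=\cB_\tau$ given by Prop.~\ref{prop:ultra}. It descends to a finitely
generated subring $R_0$ of $R$. After enlarging $R_0$, the point $\tau$ and the
isomorphism $N_F\cong\cB_\tau$ descend to $R_0[1/c]$, for some $c\neq0$ in
$R_0$. This gives one family of models in which $A_i^0=N_i$ occurs for almost
all $i$, a contradiction.

For part~2 we argue in the same way, with all $A_i$ of toric rank zero. It
suffices to find a smooth group scheme $N^+$ of finite presentation over $R$,
with generic fibre $A_F$, such that $N_i^+=A_i$ for almost all $i$. By
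Cor.~\ref{cor:phi}, $N(R)$ has finite index in $A_F(F)$. If the index is $1$,
take $N^+=N$. Otherwise choose coset representatives $x_\alpha$, and $c\neq0$
in $R$ such that all $x_\alpha$ lie in $N(R[1/c])$. Then $c$ is not a unit.
Glue copies $N_\alpha$ of $N$ to one another along $N_{R[1/c]}$, identifying
$N_\alpha$ over $R[1/c]$ with $N_{R[1/c]}$ by translation by $x_\alpha$. The
relations $x_\alpha+x_\beta-x_\gamma\in N(R)$ make the result a smooth group
scheme $N^+$. For almost all $i$ we have $D_i[1/c_i]=K_i$. Then $N_i^+$ is
obtained by gluing the translates of $A_i^0$ along the generic fibre, so it
is~$A_i$.
\end{proof}

To deduce Thm.~\ref{thm:lef} we use translations, as in the arguments of Weil
and Raynaud. For a line bundle $P$ on $A_K$, let
$\phi_P\colon A_K\to A_K^\vee$ be the homomorphism
$x\mapsto{\rm t}_x^*P\otimes P^{-1}$. If $D$ is strictly henselian, then
$A^0(D)$ is Zariski dense in both fibres of $A^0$, and it remains so after any
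field extension. A non-zero section of $P$ on $A_K$ can be multiplied by an
element of $K^*$ so that it extends to $A^0$ and is non-zero on both fibres.
We then call it normalized.

\begin{lemma}\label{lem:free}
Let $D$ be strictly henselian, $L$ ample on $A_K$, and $P$ a line bundle with
$\phi_P=r\phi_L$ for some $r\geq3$. Then $P$ is generated by its sections
on~$A^0$.
\end{lemma}
\begin{proof}
The bundles $P_0=P\otimes L^{-2}$ and $L$ are ample, so they have normalized
sections $\theta_0$ and $\theta$. For $x,x'\in A^0(D)$ put $x''=-(r-2)x-x'$.
By the theorem of the square,
${\rm t}_x^*\theta_0\cdot{\rm t}_{x'}^*\theta\cdot{\rm t}_{x''}^*\theta$ is a
section of a bundle isomorphic to $P$ on $A_K$, and hence on $A^0$. Let $y$ be
a point of $A^0$. By density we can choose $x$ with $\theta_0(y+x)\neq0$, and
then $x'$ with $\theta(y+x')\neq0$ and $\theta(y+x'')\neq0$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:lef}]
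N\'eron models commute with strict henselization, and very ampleness descends
along faithfully flat base change \cite[2.7.2]{EGA}. So we assume that $D$ is
strictly henselian.

Suppose first that $A_K$ has a principal polarization $\lambda$. Let $M$ be the
pull-back of the Poincar\'e bundle by $(1,\lambda)$. It is ample, and
$\phi_M=2\lambda$. We claim that there is an $m$, depending only on $g$, for
which one can always find an affine neighbourhood $U$ of $e$ in $A^0$ and
sections $s_0\neq0,s_1,\ldots,s_r$ of $M^m$ on $A_K$ such that the functions
$f_j=s_j/s_0$ generate the $D$-algebra $\cO(U)$. If this holds with some
exponent, then it holds with all larger ones, since $M$ has a non-zero section.
So if the claim is false, there is a sequence of examples in which the exponent
$i$ fails for the $i$th one. As before, these define a principally polarized
$A_F$. Let $N$ be its model from Prop.~\ref{prop:ultra}, and take generators
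$f_j$ of the algebra of an affine neighbourhood of $e$ in $N$. Since $M$ is
ample on $A_F$, we can write $f_j=s_j/s_0$ with sections of some power $M^m$.
This passes to almost all $i$, a contradiction.

Scale the $s_j$ by a common factor so that $s_0$ is normalized. Then
$s_j=f_js_0$ is regular at the generic point of the special fibre, hence on all
of $A^0$. Let $n\geq m+3$. The $D$-module ${\rm H}^0(A^0,M^n)$ is finitely
generated, since evaluation at finitely many points of $A^0(D)$ is injective on
it. By Lemma~\ref{lem:free} it defines a morphism $\varphi$ from $A^0$ to a
projective space over $D$. Let $X$ be the closure of the image.

Let $y$ be a point of $A^0$. Choose $x\in A^0(D)$ such that $y+x\in U$ and
$s_0(y+x)\neq0$. The bundle $P=M^n\otimes{\rm t}_x^*M^{-m}$ has
$\phi_P=(n-m)\phi_M$. So it has a section $\sigma$ on $A^0$ with
$\sigma(y)\neq0$. The $\sigma\cdot{\rm t}_x^*s_j$ are sections of $M^n$, and
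the one with $j=0$ does not vanish at $y$. Therefore
\[
D[{\rm t}_x^*f_1,\ldots,{\rm t}_x^*f_r]\subset\cO_{X,\varphi(y)}
\subset\cO_{A^0,y}.
\]
The last ring is a localization of the first, and the second inclusion is
local, so it is an equality. Thus $\varphi\colon A^0\to X$ is birational and a
local isomorphism. Since $A^0$ is separated, $\varphi$ is an open immersion,
and $M^n$ is very ample.

Now let $A_K$ and $L$ be arbitrary. Give $B_K=A_K^4\times(A_K^\vee)^4$ a
principal polarization that restricts to $\phi_L$ on the first factor. By the
case just treated, $M^{n_1}$ is very ample on $B^0$, for an $n_1$ depending
only on $g$. As $A^0$ is a direct factor of $B^0$, the restriction $L_1$ of
$M^{n_1}$ to $A^0$ is very ample, and $\phi_{L_1}=2n_1\phi_L$. For
$n\geq2n_1+3$, the bundle $L^n\otimes L_1^{-1}$ is generated by its sections on
$A^0$, by Lemma~\ref{lem:free}. Hence $L^n$ is very ample.
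\end{proof}

\section{Further remarks and questions.}\label{sec:rem}
Relative very ampleness is local on the base, and it spreads out from a local
ring to a neighbourhood. So Thm.~\ref{thm:lef} holds, with the same $n(g)$,
over every Dedekind scheme and for every extension of $L$ to $A^0$.

Thm.~\ref{thm:fam} gives a uniform description of the identity component, as
minimal Weierstrass equations do for $g=1$. In part~1, every $s\in S(D)$ above
$\tau$ gives a model of $\cB_\tau$. All these models map to $A^0$, and one of
them is equal to it. So $A^0(D)$ is the union of the groups $(s^*\cU)(D)$. It
is therefore defined, in terms of $\tau$, by one existential formula in the
language of valued fields, valid for all strictly henselian $D$. It would be
useful to have an explicit version, that is, a form of Tate's algorithm in
every dimension.

Abelian varieties entered only through the embedding in a Weil restriction.
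Thm.~\ref{thm:smooth} applies to every smooth closed subgroup of the generic
fibre of a model, and so also to tori and to unipotent groups. Commutativity,
on the other hand, was used twice: to make $Q$ a group, and to obtain additive
functions rather than crossed homomorphisms. I do not know whether the
smoothenings of non-commutative group schemes are bounded.

Finally, the proofs say nothing about the size of $n(g)$ and $c(g)$. The value
$n=3$ works for elliptic curves and for good reduction, and I know of no
N\'eron model for which it fails. Is Thm.~\ref{thm:lef} true with $n(g)=3$?

\begin{thebibliography}{99}

\bibitem{AN} V.~Alexeev and I.~Nakamura. \textsl{On Mumford's construction of
degenerating abelian varieties.} Tohoku Math.\ J.~51 (1999), 399--420.

\bibitem{Anderson} G.W.~Anderson. \textsl{An elementary approach to
$L$-functions mod $p$.} J.~Number Theory~80 (2000), 291--303.

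\bibitem{AW} M.~Artin and G.~Winters. \textsl{Degenerate fibres and stable
reduction of curves.} Topology~10 (1971), 373--383.

\bibitem{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud. \textsl{N\'eron
models.} Springer-Verlag (1990).

\bibitem{SGA3} M.~Demazure and A.~Grothendieck. \textsl{Sch\'emas en groupes
(SGA~3).} Lecture Notes in Mathematics 151--153, Springer-Verlag (1970).

\bibitem{vdDS} L.~van den Dries and K.~Schmidt. \textsl{Bounds in the theory of
polynomial rings over fields. A nonstandard approach.} Invent.\ Math.~76
(1984), 77--91.

\bibitem{Edi92} B.~Edixhoven. \textsl{N\'eron models and tame ramification.}
Compositio Math.~81 (1992), 291--306.

\bibitem{Edi95} B.~Edixhoven. \textsl{On the prime-to-$p$ part of the groups of
connected components of N\'eron models.} Compositio Math.~97 (1995), 29--49.

\bibitem{ELL} B.~Edixhoven, Q.~Liu and D.~Lorenzini. \textsl{The $p$-part of
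the group of components of a N\'eron model.} J.~Algebraic Geom.~5 (1996),
801--813.

\bibitem{FC} G.~Faltings and C.-L.~Chai. \textsl{Degeneration of abelian
varieties.} Springer-Verlag (1990).

\bibitem{Gardeyn} F.~Gardeyn. \textsl{A Galois criterion for good reduction of
$\tau$-sheaves.} J.~Number Theory~97 (2002), 447--471.

\bibitem{EGA} A.~Grothendieck. \textsl{\'El\'ements de g\'eom\'etrie
alg\'ebrique IV.} Publ.\ Math.\ IH\'ES 20, 24, 28, 32 (1964--1967).

\bibitem{SGA7} A.~Grothendieck. \textsl{Mod\`eles de N\'eron et monodromie.}
SGA~7, Expos\'e~IX, Lecture Notes in Mathematics 288, Springer-Verlag (1972).

\bibitem{KW} S.~Kaib and A.~Werner. \textsl{Abeloid varieties over higher rank
valued fields: Raynaud uniformization and N\'eron models.} arXiv:2610.01354.

\bibitem{Kollar} J.~Koll\'ar. \textsl{N\'eron models, minimal models, and
birational group actions.} arXiv:2502.13800.

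\bibitem{LO} H.W.~Lenstra and F.~Oort. \textsl{Abelian varieties having purely
additive reduction.} J.~Pure Appl.\ Algebra~36 (1985), 281--298.

\bibitem{LY} N.~Looper and J.W.~Yap. \textsl{Uniform boundedness of small
points on abelian varieties over function fields.} arXiv:2603.23396.

\bibitem{Lor90} D.~Lorenzini. \textsl{Groups of components of N\'eron models of
jacobians.} Compositio Math.~73 (1990), 145--160.

\bibitem{Lor93} D.~Lorenzini. \textsl{On the group of components of a N\'eron
model.} J.~reine angew.\ Math.~445 (1993), 109--160.

\bibitem{MRR} A.~Mayeux, T.~Richarz and M.~Romagny. \textsl{N\'eron blowups and
low-degree cohomological applications.} arXiv:2001.03597.

\bibitem{GIT} D.~Mumford, J.~Fogarty and F.~Kirwan. \textsl{Geometric invariant
theory.} Third edition, Springer-Verlag (1994).

\bibitem{Neron} A.~N\'eron. \textsl{Mod\`eles minimaux des vari\'et\'es
ab\'eliennes sur les corps locaux et globaux.} Publ.\ Math.\ IH\'ES~21 (1964),
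5--128.

\bibitem{Raynaud} M.~Raynaud. \textsl{Faisceaux amples sur les sch\'emas en
groupes et les espaces homog\`enes.} Lecture Notes in Mathematics 119,
Springer-Verlag (1970).

\bibitem{RG} M.~Raynaud and L.~Gruson. \textsl{Crit\`eres de platitude et de
projectivit\'e.} Invent.\ Math.~13 (1971), 1--89.

\bibitem{Stacks} The Stacks Project Authors. \textsl{The Stacks Project.}

\bibitem{Tate} J.~Tate. \textsl{Algorithm for determining the type of a
singular fiber in an elliptic pencil.} Lecture Notes in Mathematics 476,
Springer-Verlag (1975), 33--52.

\bibitem{Zarhin} Yu.G.~Zarhin. \textsl{A finiteness theorem for unpolarized
abelian varieties over number fields with prescribed places of bad reduction.}
Invent.\ Math.~79 (1985), 309--321.

\end{thebibliography}
\end{document}
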